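\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\rdet}{\operatorname{det}^{\prime}}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\add}{sum}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
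\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Fried's conjecture for cusped surfaces of variable curvature]{The twisted Ruelle zeta function and Fried's conjecture for cusped surfaces of variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}\noindent
Let $M$ be a non-compact orbisurface of finite area whose curvature is pinched between two negative constants and has bounded gradient. Nothing else is assumed about the cusps. Let $\chi$ be a unitary multiplier system of any dimension and any real weight $2k$. Let $R(s;\chi)$ be the twisted Ruelle zeta function, and let $P(s;\chi)$ be the matrix of Dirichlet series formed from the sojourn times of the geodesics which join two cusps. We prove that $R(s;\chi)\det P(s;\chi)$ is holomorphic for $\Re(s)>0$ and continues meromorphically across the imaginary axis. For $k\notin\Z$ we evaluate this function at $s=0$. The value does not depend on the metric, and its modulus is the Reidemeister torsion of the unit tangent bundle times an explicit contribution of the cusps. This establishes Fried's conjecture for such surfaces. For $k\in\Z$ we show that the order at $s=0$ is topological, which is the analogue for cusped surfaces of the theorem of Dyatlov and Zworski. If $\chi$ has no fixed vectors at the cusps, these are statements about $R(s;\chi)$ itself. In constant curvature we recover the formulas of Jorgenson, Lee and Smajlovi\'c without the trace formula, and we determine the sign which they left open.
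\end{abstract}

\maketitle

\section{Introduction}

\subsection{R-torsion and closed geodesics}
Reidemeister torsion, or R-torsion, is computed from a cell decomposition of a manifold and a flat bundle on it. The Ruelle zeta function is an Euler product over closed geodesics, so it depends on a Riemannian metric. Fried \cite{Fr86a,Fr86b} discovered that for compact hyperbolic manifolds and orbisurfaces, with an acyclic unitary twist, the value of the zeta function at $s=0$ is the R-torsion of the unit tangent bundle. He conjectured that this remains true in variable negative curvature \cite{Fr95}.

For closed surfaces the picture is well understood. The conjecture follows from work of S\'anchez-Morgado \cite{SM96} and of Dang, Guillarmou, Rivi\`ere and Shen \cite{DGRS20}. When the twist is not acyclic, the order at $s=0$ is topological, by Dyatlov and Zworski \cite{DZ17} and by Ceki\'c and Paternain \cite{CP20}. For closed negatively curved three-manifolds, in contrast, Becker and Lawton \cite{BL26} have recently given counterexamples.

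\subsection{Surfaces with cusps}
For hyperbolic orbisurfaces of finite area, Jorgenson, Lee and Smajlovi\'c \cite{JLS24} treat all unitary multiplier systems, extending work of Teo \cite{Te20}. They derive a functional equation for the product of the Ruelle zeta function and the scattering determinant. From it they read off the order at $s=0$ and, up to sign, the lead term. The argument rests on the Selberg trace formula and so requires constant curvature.

In variable curvature it is not clear that there is a value at $s=0$ to discuss. The geodesics which wind many times around a cusp have lengths which depend on the fine shape of that cusp. For example, there are finite area surfaces of pinched negative curvature whose orbital Poincar\'e series converges at its critical exponent \cite{DPPS}. By Landau's theorem such a series has no meromorphic continuation to that point, let alone to $s=0$.

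\subsection{The results of this article}
We show that the shape of the cusps is no obstacle for the product considered in \cite{JLS24}. Let $M$ have genus $g$, with $\tau\geq1$ cusps and $\rho$ elliptic points. Let it carry any complete metric of finite area whose curvature is pinched between negative constants and has bounded gradient. Let $\chi$ be a unitary multiplier system of dimension $m$ and weight $2k$, and put
\begin{equation}\label{e:Lambda}
\Lambda(s;\chi)=R(s;\chi)\det P(s;\chi).
\end{equation}
Here $P(s;\chi)$ is a matrix of Dirichlet series which counts the geodesics joining two cusps. Its size is the parabolic degree of singularity $\tau_0$ of $\chi$, so that $\Lambda=R$ when $\tau_0=0$. In constant curvature $\det P$ is the Dirichlet series part of the scattering determinant. Precise definitions are given in Section \ref{s:prelim}.

First, we prove in Theorem \ref{t:cont} that $\Lambda(s;\chi)$ is holomorphic for $\Re(s)>0$ and meromorphic in a half plane $\Re(s)>-\epsilon$.

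Second, let $k\notin\Z$. We prove in Theorem \ref{t:zero} that $\Lambda(s;\chi)$ is regular at $s=0$, and that
\[
\Lambda(0;\chi)=\frac{(1-e^{-2\pi ik})^{m(2g-2+\rho+\tau)}}{(1-e^{2\pi ik})^{\tau_0}}
\prod_{j=1}^{\rho}\det\big(1-\chi(R_j)\big)^{-1}\prod_{j=1}^{\tau}\det\big(1-\chi(S_j)^{-1}\big|V_j^\perp\big)^{-1}
\]
for every such metric. Here $R_j$ and $S_j$ are the elliptic and parabolic generators, and $V_j$ is the fixed space of $\chi(S_j)$. Taking absolute values gives Fried's conjecture for $M$; see Corollary \ref{c:fried}.

Third, let $k\in\Z$. We prove, also in Theorem \ref{t:zero}, that
\[
\ord_{s=0}\Lambda(s;\chi)=m(2g-2+\rho+\tau)-\tau_0-\tilde\tau_0,
\]
where $\tilde\tau_0$ is the elliptic degree of singularity. For the trivial multiplier system the order is $2g-2$.

When $\tau_0>0$ we make no claim about the two factors of \eqref{e:Lambda} separately. We also do not compute the lead coefficient for $k\in\Z$.

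\subsection{Comparison with earlier work}
The closest result is \cite[Theorem 3.6]{JLS24}, whose non-compact case is Theorem \ref{t:zero} for constant curvature, up to sign. Park \cite{Pa09} treats torsion for cusped hyperbolic manifolds of higher dimension, again by the trace formula. Non-unitary twists on closed surfaces are studied in \cite{BFS} and \cite{HT26}. Hadfield \cite{Ha18} finds the order at zero for compact negatively curved surfaces with convex boundary, and Dang and Rivi\`ere \cite{DR} evaluate Poincar\'e series at zero on closed surfaces. For metrics of variable curvature whose cusps are exactly hyperbolic, the resolvent of the geodesic flow is continued in \cite{BW22}, and sojourn times are used in \cite{Bo15} to study the scattering determinant of the Laplacian. We know of no earlier result on the Ruelle zeta function at zero for a cusped surface of variable curvature.

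Our method uses transfer operators on the circle at infinity. The summation over parabolic elements is modelled on Mayer's operator \cite{Ma91}, and cocycles on an ideal tessellation are used as in \cite{BLZ15}. The Fredholm determinant in Section \ref{ss:det} is a version of the sharp determinant of Baladi and Ruelle \cite{BR96}, which goes back to the kneading theory of Milnor and Thurston. Spaces of generalized bounded variation were applied to transfer operators by Keller \cite{Ke85}. The identity \eqref{e:factor} is in the spirit of Bass's proof of Ihara's formula \cite{Ba92}.

There are two new steps. The part of the transfer operator which cannot be continued has finite rank, and we show that removing it multiplies the determinant by $\det P$, up to explicit factors. Then, for $k\in\Z$, we exclude Jordan chains at $s=0$ by a positivity argument on the ideal polygons, which replaces the microlocal argument of \cite{DZ17}.

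\subsection{Organization of the article}
Section \ref{s:prelim} contains definitions and two geometric lemmas. In Section \ref{s:transfer} we express $R(s;\chi)$ as a Fredholm determinant. In Section \ref{s:cont} we continue $\Lambda(s;\chi)$, and in Section \ref{s:zero} we study it at $s=0$. Section \ref{s:torsion} compares the result with R-torsion.

\section{Preliminaries}\label{s:prelim}

\subsection{Basic notation}
Let $X$ be a smooth, complete, simply connected, oriented surface whose curvature $K$ satisfies
\[
-b^2\leq K\leq -a^2<0\qquad\text{and}\qquad\sup|dK|<\infty .
\]
Let $\Gamma$ be a discrete group of orientation preserving isometries such that $M=\Gamma\backslash X$ has finite area and is not compact. Then $M$ is an orbisurface of some genus $g$, with finitely many cusps \cite{Eb80}. Let $\tau\geq 1$ be the number of cusps, and let $\nu_1,\dots,\nu_\rho$ be the orders of the elliptic points. The Euler characteristic $2-2g-\tau-\sum_j(1-\nu_j^{-1})$ is negative.

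We orient the circle $\partial X$ counterclockwise and write $[p,q]$ for the closed arc which runs from $p$ to $q$. The set of parabolic fixed points is denoted by $\cC$, and the stabilizer of $p\in\cC$ by $\Gamma_p$.

\subsection{Unitary multiplier systems}
Let $\tilde\Gamma$ be the group of all lifts of elements of $\Gamma$ to the universal cover of $\partial X$. It is the fundamental group of the unit tangent bundle $SM$. Let $z\in\tilde\Gamma$ be one full clockwise turn. A \emph{multiplier system of weight $2k$} is a unitary representation $\chi$ of $\tilde\Gamma$, on a space $V$ of dimension $m$, such that $\chi(z)$ is the scalar
\[
\lambda=e^{-2\pi ik}.
\]
For Fuchsian groups this is equivalent to the definition used in \cite{Fi87,JLS24}. The representation defines a flat Hermitian bundle $\cV$ over $\partial X$ with an action of $\Gamma$. Parallel transport once around $\partial X$, counterclockwise, is multiplication by $\lambda$.

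Hyperbolic and parabolic elements are always lifted so as to have a fixed point. Let $S_1,\dots,S_\tau$ generate the stabilizers of inequivalent cusps, chosen so that they move points of $\partial X$ counterclockwise. Let $R_1,\dots,R_\rho$ be the lifts of elliptic generators which satisfy $R_j^{\nu_j}=z$. Put $V_j=\ker(1-\chi(S_j))$ and
\[
\tau_0=\sum_{j=1}^\tau\dim V_j,\qquad \tilde\tau_0=\sum_{j=1}^\rho\dim\ker(1-\chi(R_j)),\qquad
\kappa=\prod_{j=1}^\tau\det\big(1-\chi(S_j)\big|V_j^\perp\big).
\]
Let $V_0$ be the space of $\chi$-invariant vectors and $m_0=\dim V_0$. Thus $m_0=0$ if $k\notin\Z$.

Let $W$ be the space of $\Gamma$-equivariant families $(v_p)_{p\in\cC}$ with $v_p\in\cV_p$. It has dimension $\tau_0$. Inner products on spaces of equivariant families are given by summing over orbit representatives.

\subsection{The Ruelle zeta function and the scattering series}
For $\Re(s)$ large, put
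\[
R(s;\chi)=\prod_\gamma\det\big(1-\chi(\gamma)e^{-s\ell(\gamma)}\big),
\]
where $\gamma$ runs over the primitive hyperbolic conjugacy classes of $\Gamma$ and $\ell(\gamma)$ is the translation length.

By a \emph{horofunction} $h$ we mean a Busemann function with any additive normalization. It tends to $-\infty$ at its center, which is a point of $\partial X$. Choose horofunctions $h_p$ centered at the points $p\in\cC$, equivariantly. Put
\[
\sigma_x(h)=h(x)\quad(x\in X),\qquad \delta_p(h)=\min_X\,(h+h_p)\quad(h\text{ not centered at }p).
\]
The minimum is attained exactly on the geodesic which joins the two centers. Thus $\delta(p,q)=\delta_p(h_q)$ is the sojourn time of the geodesic from $p$ to $q$, in the sense of Guillemin \cite{Gu77}.

A \emph{section of degree $s$} over an arc assigns to each horofunction $h$, centered at a point $\eta$ of the arc, a vector $f(h)\in\cV_\eta$, in such a way that $f(h+c)=e^{-sc}f(h)$. For $v\in W$ and $p\in\cC$ we have the section
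\[
e_p(h)=e^{-s\delta_p(h)}v_p
\]
over $\partial X\setminus\{p\}$, where $v_p$ is transported counterclockwise from $p$ to the center of $h$. Let $\Pi_q$ be the orthogonal projection of $\cV_q$ onto its $\Gamma_q$-invariants. For $\Re(s)$ large, define $P(s;\chi):W\to W$ by
\[
(P(s;\chi)v)_q=\sum_{p\in\Gamma_q\backslash(\cC\setminus\{q\})}\Pi_q\,e_p(h_q).
\]
A different choice of the $h_p$ multiplies $\det P$ by $e^{cs}$ for a constant $c$, which affects none of our statements.

If $K=-1$ and the cusps are normalized as usual, then $\delta(p,q)=2\log|c|$, where $c$ is the lower left entry of the corresponding double coset. The scattering determinant is then a constant multiple of
\[
\left(\frac{\Gamma(s)\Gamma(s-\frac12)}{\Gamma(s-k)\Gamma(s+k)}\right)^{\tau_0}\det P(s;\chi);
\]
see \cite[Section 1.5]{Fi87}. From now on we omit $\chi$ from the notation.

\subsection{Geometry at infinity}
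Let $\theta_x$ be the visual angle on $\partial X$ as seen from $x\in X$. The first lemma is in essence classical and goes back to Hopf.

\begin{lemma}\label{l:shadow}
There is an $\alpha\in(0,1)$ such that the $\theta_x$ define a $C^{1+\alpha}$ structure on $\partial X$ and the following holds. Let $r\geq1$ and $x,y\in X$. Let $A$ be the set of $\eta$ for which the ray $[x,\eta)$ passes within distance $r$ of $y$. Use $\theta_y$ as the coordinate on $A$. Then, with bounds which do not depend on $x$ and $y$:
\begin{enumerate}
\item[(i)] $\log\theta_x'$ has bounded $\alpha$-H\"older seminorm, and $\theta_x'=O(e^{-a\,d(x,y)})$;
\item[(ii)] $\sigma_x-\sigma_y=d(x,y)+O(1)$, and $(\sigma_x-\sigma_y)'$ is bounded in $C^\alpha$.
\end{enumerate}
The last bound also holds when $x$ and $\sigma_x$ are replaced by $p\in\cC$ and $\delta_p$.
\end{lemma}

\begin{proof}
Suppose first that $d(x,y)\leq1$. Let $w$ move on the circle of large radius $T$ about $x$, and let $\theta,\tilde\theta$ be its angles as seen from $x,y$. Then
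\[
d\tilde\theta/d\theta=\cos\angle_w(x,y)\;J_x(w)/J_y(w),
\]
where $J_x,J_y$ are the Jacobi fields of the two systems of polar coordinates. Their logarithmic derivatives are at least $a$ and solve $\dot u+u^2+K=0$. The points of $[x,w]$ and $[y,w]$ at distance $T-t$ from $w$ are $O(e^{-at})$ apart. Since $dK$ is bounded, the two solutions differ there by $O(e^{-at})$ for $t\geq2$.

Hence $\log(d\tilde\theta/d\theta)$ is bounded. Up to an error $O(e^{-at})$, it equals the logarithm of the ratio of the two Jacobi fields at time $t$. Now $d(x,w)-d(y,w)$ is the integral over $[x,y]$ of the cosine of the angle to $w$, so it is uniformly Lipschitz in $\theta$. Therefore the logarithm of the ratio at time $t$ is Lipschitz in $\theta$ with constant $O(e^{Ct})$. Optimizing in $t$ and letting $T\to\infty$ shows that $\log\theta_x'$ is bounded in $C^\alpha$. The same integral of cosines gives (ii).

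In general, let $x_j\in[x,y]$ be the point at distance $j$ from $y$. By comparison, $\theta_{x_j}(A)$ has length $O(e^{-aj})$, while the length of $\theta_y(A)$ is bounded below. Apply the first case to consecutive points $x_j$ and sum. This shows first that $\log\theta_{x_j}'$ has bounded oscillation, so that $\theta_{x_j}'=O(e^{-aj})$. Summing again gives (i) and (ii). Finally, $\delta_p$ is the limit of $\sigma_x+h_p(x)$ as $x\to p$ along a ray.
\end{proof}

The next lemma is the only estimate which we need in a cusp. Fix $o\in X$ and measure arcs by $\theta_o$.

\begin{lemma}\label{l:cusp}
Let $S\in\Gamma_p$ be non-trivial and let $A\subset\partial X\setminus\{p\}$ be a compact arc. Put $A_n=S^nA$ and $\ell_n=(\sigma_o-\delta_p)\circ S^n|_A$. Let $r_n$ be the largest distance from $p$ to a point of $A_n$. If $\epsilon<a/8$, then
\[
\sum_{n\geq0}e^{\epsilon\max\ell_n}\big(|A_n|+r_n^{1/4}\|\ell_n'\|_{C^\alpha}\big)<\infty .
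\]
\end{lemma}

\begin{proof}
We have $\ell_n=\sigma_{S^{-n}o}-\delta_p$, and the rays from $S^{-n}o$ to $A$ pass within bounded distance of $o$. Hence $\ell_n=2j+O(1)$, where $j=j(n)$ is the integer part of $\frac12d(o,S^no)$. Let $x_j\in[o,p)$ be the point at distance $j$ from $o$.

Up to a bounded error, $\frac12(\sigma_o-\delta_p)(\eta)$ is the distance from $o$ to the center of the triangle $(o,p,\eta)$. So for $\eta\in A_n$ all three sides of this triangle pass within bounded distance of $x_j$. Moreover $[x_j,\eta)$ passes within bounded distance of $S^no$. By Lemma \ref{l:shadow}, the derivative of $\sigma_o-\delta_p$ with respect to $\theta_{x_j}$ is bounded in $C^\alpha$ on $A_n$, and $\theta_{x_j}\circ S^n$ has bounded distortion on $A$. Thus $\|\ell_n'\|_{C^\alpha}=O(|\theta_{x_j}(A_n)|)$.

The arcs $A_n$ have bounded overlap. For fixed $j$ we therefore have
\[
\sum_{j(n)=j}\|\ell_n'\|_{C^\alpha}=O(1),\qquad \sum_{j(n)=j}|A_n|=O(e^{-aj}),\qquad r_n=O(e^{-aj(n)}).
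\]
The series is thus dominated by $\sum_je^{(2\epsilon-a/4)j}$.
\end{proof}

\subsection{Reduced determinants}
Let $A$ be an endomorphism of a vector space $\mathcal D$ such that $A-1$ has finite rank. Let $i:W\to\mathcal D$ be injective and $l:\mathcal D\to W$ surjective, with $Ai=0$ and $lA=0$. There is a number $\rdet(A;i,l)$ such that
\begin{equation}\label{e:rdet}
\det(A+\xi\psi)=\rdet(A;i,l)\det(\psi i)\det(l\xi)
\end{equation}
for all $\xi:W\to\mathcal D$ and $\psi:\mathcal D\to W$. Indeed, if $\psi i$ and $l\xi$ are invertible, then $A+\xi\psi$ is the direct sum of the map $iW\to\xi W$ and the map $\ker\psi\cong\mathcal D/iW\to\ker l$ induced by $A$. Otherwise both sides vanish. Here $W$ may be any space of finite dimension.

We need one example. Let $u$ be unitary, and let $\cP$ act by $(\cP c)_n=c_{n\pm1}$ on the sequences which satisfy $c_{n+d}=uc_n$. Let $i$ be the inclusion of $\ker(1-u)$ as the constant sequences. Then
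\begin{equation}\label{e:cyclic}
\rdet(1-\cP;i,i^*)=\det\big(1-u^{\pm1}\big|\ker(1-u)^\perp\big),
\end{equation}
as one sees by diagonalizing $u$.

\section{Transfer operators}\label{s:transfer}

\subsection{Coding by an ideal tessellation}
Cut $M$, along finitely many disjoint arcs which run from cusp to cusp, into discs with at most one elliptic point each. Lift the arcs to $X$, straighten them to geodesics, and discard duplicates. This gives a $\Gamma$-invariant tessellation of $X$ by finite ideal polygons, called \emph{tiles}, with vertex set $\cC$. Its dual graph is a tree.

An edge with endpoints $p,q$ determines two arcs $I=[p,q]$ and $\bar I=[q,p]$. Let $\cE$ be the set of all these arcs. The group $\Gamma$ acts freely on $\cE$. Let $\Delta(I)$ be the tile which adjoins the edge on the side of $I$. Its other edges divide $I$ into at least two arcs $J\in\cE$. We call these the \emph{children} of $I$, we call $I$ a \emph{parent} of $J$, and we call $t=(I,J)$ a \emph{pair}.

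A pair has type $+$ if $I$ and $J$ have the same terminal point, and type $-$ if they have the same initial point. These are the \emph{end pairs}. For an end pair $t=(I,J)$ we use the following notation:
\begin{itemize}
\item $p_t$ is the common endpoint of $I$ and $J$, and $q_t$ is the other endpoint of $J$;
\item $J_t$ is the closure of what remains of $J$ when its child at $p_t$ is removed;
\item $t^*$ is the unique pair $(I',I)$ of the same type as $t$.
\end{itemize}
For any other pair, called \emph{inner}, we put $J_t=J=[q_t,p_t]$. In all cases $J_t$ is a compact arc in the interior of $I$.

For instance, let $q_n$, $n\in\Z$, be the neighbours of $p\in\cC$ in counterclockwise order. The pairs of type $+$ at $p$ are
\begin{equation}\label{e:tn}
t_n=([q_{n-1},p],[q_n,p]),\qquad\text{with}\qquad J_{t_n}=[q_n,q_{n+1}],\quad t_n^*=t_{n-1}.
\end{equation}

All families indexed by pairs or arcs are assumed to be $\Gamma$-equivariant. Put $(\cP F)_t=F_{t^*}$ for end pairs and $(\cP F)_t=0$ for inner pairs. If each $f_t$ is a section of degree $s$ over $J_t$, put
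\[
(\cN f)_t=\sum_{(I',I)\neq t^*}f_{(I',I)}\big|_J\qquad\text{for }t=(I,J).
\]
The sum is over parents $I'$ of $I$, and nothing is omitted if $t$ is inner. Each term is defined on all of $J$. The transfer operator is
\[
(\cL_sf)_t=\sum_{n\geq0}(\cP^n\cN f)_t\big|_{J_t}.
\]
Thus $(\cL_sf)_t$ is the sum of $f_{t'}$ over a set of pairs $t'$, which we call the \emph{predecessors} of $t$. For fixed $t'=(I',I)$, the arcs $J_t$ of its successors have disjoint interiors. They cover $J_{t'}$ except for the endpoints of $I$, at which they accumulate.

\subsubsection{Coordinates}
A \emph{gauge} over an arc is a function $\sigma$ of horofunctions such that $\sigma-\sigma_o$ is a $C^{1+\alpha}$ function of the center. Choose gauges $\sigma_t$ over $J_t$, equivariantly, with $\sigma_t=\delta_{p_t}$ for end pairs. Identify each $J_t$ with $[0,1]$, equivariantly, by a $C^{1+\alpha}$ chart in which $q_t=0$. We write $f_t$ as $e^{-s\sigma_t}$ times a function on $[0,1]$ whose values are parallel sections of $\cV$ over $J$. The symbols $f(0)$, $f(1)$ and $f'$ refer to these functions.

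Let $C$ be the finite dimensional space of families for which these functions are constant. Let $BV$ be the space of families of functions of bounded $\frac1\alpha$-variation, and let $\cB'\subset BV$ consist of the continuous ones. We regard their elements as one-forms. We identify
\[
\cB=\{f:f'\in\cB'\}\quad\text{with}\quad C\oplus\cB'\qquad\text{by}\qquad f\mapsto(f(0),f').
\]
These spaces do not depend on $s$. After choosing orbit representatives we can write
\[
\cL_s^nf=\sum_\phi w_\phi\cdot f\circ\phi,\qquad w_\phi=\chi_\phi e^{-s\ell_\phi}.
\]
Here the \emph{$n$-step branches} $\phi$ are the inclusions $J_t\subset J_{t'}$ for $n$-fold predecessors $t'$ of $t$. The matrix $\chi_\phi$ is unitary and $\ell_\phi=\sigma_{t'}-\sigma_t$.

Choose points $o_t$ on the edge of $I$, for $t=(I,J)$, equivariantly. The rays from $o_{t'}$ to $J_t$ cross this edge within bounded distance of $o_t$. By Lemma \ref{l:shadow}, $\ell_\phi=d(o_t,o_{t'})+O(1)$, the functions $\ell_\phi'$ are uniformly bounded in $C^\alpha$, and the functions $\log|\phi'|$ are uniformly H\"older. Moreover, with constants independent of $n$ and with $c>0$,
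\begin{equation}\label{e:branches}
|\phi'|=O(e^{-a\ell_\phi}),\qquad \ell_\phi\geq cn-O(1),\qquad\sum_\phi\max|\phi'|=O(1).
\end{equation}
For the second bound, note that $\ell_\phi\geq1$ for all large $n$ because $\Gamma$ is discrete, and that $\ell_\phi$ is additive under composition. The third holds because the images have disjoint interiors.

Apart from finitely many, the one-step branches form finitely many sequences of the kind in Lemma \ref{l:cusp}. Let $r_\phi$ be the largest distance from a point of the image of $\phi$ to $\{0,1\}$. Fix $0<\epsilon<\min(a/8,a\alpha)$. Then, summing over one-step branches,
\begin{equation}\label{e:summable}
\sum_\phi\big(\|w_\phi\phi'\|_{C^\alpha}+r_\phi^{1/4}\|w_\phi'\|_{C^\alpha}\big)<\infty\qquad\text{locally uniformly for }\Re(s)>-\epsilon .
\end{equation}

\subsection{The operator on one-forms}
By \eqref{e:summable}, the operator $\cL_s'G=\sum_\phi w_\phi\phi'\,G\circ\phi$ is holomorphic for $\Re(s)>-\epsilon$, both on $BV$ and on $\cB'$.

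For $I=[p,q]\in\cE$, put $D_I=\delta_p-\delta_q$. This is a function on $\partial X\setminus\{p,q\}$, and it is strictly increasing on $I$. Indeed, if $p,\eta,\eta',q$ are in this order, then the geodesics $(p,\eta')$ and $(q,\eta)$ cross, and evaluating the four horofunctions at the crossing gives $D_I(\eta')>D_I(\eta)$. By telescoping,
\begin{equation}\label{e:D}
D_J=\sum_{I\text{ parent of }J}D_I .
\end{equation}
Define $\omega\in\cB'$ by $\omega_{(I,J)}=dD_I$.

\begin{proposition}\label{p:forms}
The resolvent $(1-\cL_s')^{-1}$ is meromorphic for $\Re(s)>-\epsilon$, with polar parts of finite rank. It is holomorphic for $\Re(s)>0$ and has at most a simple pole at $s=0$. The kernel of $1-\cL_0'$ is $\omega V_0$. Furthermore, $dD_I>0$ on the interior of $I$.
\end{proposition}

\begin{proof}
Summing over $n$-step branches, put $\cF_nG=\sum_\phi w_\phi\phi'\,G(\phi(0))$. This operator is compact and takes values in $\cB'$. H\"older's inequality and the disjointness of the images give
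\[
\|(\cL_s')^nG-\cF_nG\|\leq C_s\sum_\phi\max|w_\phi\phi'|\,\var\big(G|_{\operatorname{im}\phi}\big)
\leq C_s\Big(\sum_\phi\max|w_\phi\phi'|^{\frac1{1-\alpha}}\Big)^{1-\alpha}\var G .
\]
We have $|w_\phi\phi'|=O(|\phi'|^{1-\epsilon/a})$, so the right side tends to zero as $n\to\infty$ by \eqref{e:branches}. Hence the essential spectral radius is less than one, and fixed vectors are continuous. Also by \eqref{e:branches}, the spectral radius is less than one for $\Re(s)>0$, and the powers of $\cL_0'$ are bounded. The analytic Fredholm theorem now gives the continuation, and the eigenvalue $1$ of $\cL_0'$ is semisimple.

Consider for a moment the scalar operator $\cL_0'$, without the matrices $\chi_\phi$. It is positive and preserves the total integral. By \eqref{e:D} we have $\cL_0'\omega\leq\omega$, so equality holds. If $\omega_t$ vanished at a point $x$, then $\omega$ would vanish at $\phi(x)$ for every branch defined on $J_t$. Since $\omega$ is H\"older and the branches contract, the identity $\omega=(\cL_0')^n\omega$ would then give $\omega_t=0$, contrary to strict monotonicity. So $\omega>0$. Each $I$ lies in $J_t$ for a pair $t$ of its ancestors, and then $dD_I\geq\omega_t>0$.

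Now let $\cL_0'G=G$ and put $u=G/\omega$. Then $u(x)$ is an average, with positive weights, of the vectors $\chi_\phi u(\phi(x))$. Averaging $|u|^2$ with the same weights does not change its integral against $\omega$. By strict convexity, $u(x)=\chi_\phi u(\phi(x))$ for all branches. Since the branches contract, each $u_t$ is parallel. Extend $u_{(I,J)}$ to a parallel section over $I$.

These sections agree for a pair and its predecessors, and an end pair $t$ has a common predecessor with $t^*$. Hence $u_{(I,J)}=u_I$ depends only on $I$, and $u_I|_J=u_J$. The two arcs cut off by adjacent sides of a tile have a common parent. So the $u_I$ are restrictions of one invariant parallel section over $\partial X$, that is, of an element of $V_0$.

The spectral projection $\Pi$ onto $\omega V_0$ is given by integrating the $V_0$-component. We have $\Pi\,\partial_s\cL_s'|_{s=0}\,\Pi=-\bar\ell\,\Pi$, where $n\bar\ell$ is an average of $\ell_\phi$ over the $n$-step branches. Thus $\bar\ell>0$ by \eqref{e:branches}, and the pole is at most simple.
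\end{proof}

\subsection{A Fredholm determinant}\label{ss:det}
We view $\cB=C\oplus\cB'$ as a space of functions on a finite union of points and intervals, and we put $\cL_s^\flat=0\oplus\cL_s'$. Evaluation of $f$ at a point is integration of $(f(0),f')$ against a bounded function.

Let $\bar f$ be the affine function with the same values as $f$ at $0$ and $1$, and put
\[
\cM_sf=\Big(0,\ \sum_\phi w_\phi'\cdot(f-\bar f)\circ\phi\Big).
\]
We have $f(x)-\bar f(x)=\int_0^1(1_{y\leq x}-x)f'(y)\,dy$. Put $d(y)=\min(y,1-y)$. Within distance $r$ of $\{0,1\}$, the function $x\mapsto1_{y\leq x}-x$ has $BV$ norm $O((r/d(y))^{1/4})$. By \eqref{e:summable}, $\cM_s$ is an integral operator, holomorphic for $\Re(s)>-\epsilon$, whose kernel has norm $O(d(y)^{-1/4})$ in $BV$ as a function of $x$. It maps $L^2$ into $\cB$, and $\cM_0=0$.

Call a family $T_s$ of operators on $\cB$ \emph{admissible} if $T_s-(1-\cL_s^\flat-\cM_s)$ is a finite sum of point evaluations, with coefficients in $\cB$ which are holomorphic for $\Re(s)>-\epsilon$. Then $(1-\cL_s^\flat)^{-1}T_s=1+K_s$, where the kernel of $K_s$ is defined pointwise and is $O(d(y)^{-1/4})$. We let $\Det T_s$ be Fredholm's series for $\det(1+K_s)$. It converges by Hadamard's inequality. It equals the Hilbert--Schmidt regularized determinant times $\exp\Tr K_s$, where $\Tr$ denotes the integral over the diagonal.

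\begin{proposition}\label{p:det}
Let $T_s$ be admissible.
\begin{enumerate}
\item[(i)] $\Det T_s$ is meromorphic for $\Re(s)>-\epsilon$. It is holomorphic wherever $1-\cL_s'$ is invertible.
\item[(ii)] For $\Re(s)$ large, $T_s-(1-\cL_s)$ has finite rank and $\Det T_s=R(s)\det\big(T_s(1-\cL_s)^{-1}\big)$.
\item[(iii)] Suppose that $T_s(f_0+sf_1)=O(s^2)$, with $f_0,f_1\in\cB$, implies $f_0=0$. Then
\[
\ord_{s=0}\Det T_s=\dim\ker T_0-m_0.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from Proposition \ref{p:forms}, since the polar parts of $K_s$ have finite rank.

For (ii), take $\Re(s)$ so large that $\sum_{\gamma\in\Gamma}e^{-\Re(s)d(o,\gamma o)}$ converges. Then $\sum\|w_\phi\|_{C^{1+\alpha}}$ converges when taken over the branches with any number of steps. The operator $\cL_s^n-(\cL_s^\flat)^n$ is the sum over $n$-step branches of the integral operators
\[
f\mapsto\big(w_\phi(0)f(\phi(0)),\ w_\phi'\cdot f\circ\phi\big).
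\]
Such an operator contributes to $\Tr$ only if $\phi$ maps its interval into itself. In that case $\phi$ has a unique fixed point $x_\phi$, and the contribution is
\[
\tr w_\phi(0)+\int_0^1\tr w_\phi'(x)\,1_{x\leq\phi(x)}\,dx=\tr w_\phi(x_\phi).
\]

These branches describe the periodic lines in the dual tree which do not circle a single cusp. So their primitive cycles correspond bijectively to the primitive hyperbolic classes $\gamma$, and $w_\phi(x_\phi)$ is conjugate to $\chi(\gamma)^{-1}e^{-s\ell(\gamma)}$. A change of variables shows that $\Tr(\cL_s^\flat K)=\Tr(K\cL_s^\flat)$ for bounded kernels $K$. Therefore
\[
\frac d{du}\log\det\big((1-u\cL_s^\flat)^{-1}(1-u\cL_s)\big)=-\sum_{n\geq1}u^{n-1}\Tr\big(\cL_s^n-(\cL_s^\flat)^n\big).
\]
Integrate from $0$ to $1$ and replace $\gamma$ by $\gamma^{-1}$. This gives $\Det(1-\cL_s)=R(s)$. Now (ii) follows because Fredholm's determinant is multiplicative.

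For (iii), let $\Pi$ be the spectral projection from the proof of Proposition \ref{p:forms}. The family $\Theta_s=(1-\cL_s^\flat)(1-\Pi+s^{-1}\Pi)$ is holomorphic and invertible at $s=0$. Thus $\Theta_s^{-1}T_s-1$ is a holomorphic family of Hilbert--Schmidt operators, which map $L^2$ into $\cB$, and $\det(\Theta_s^{-1}T_s)=s^{m_0}\Det T_s$. By hypothesis this family has no Jordan chain of length two at $s=0$. So its determinant vanishes there to order $\dim\ker T_0$.
\end{proof}

\section{The continuation of $R(s)\det P(s)$}\label{s:cont}

\subsection{Three identities at the cusps}
Define $E=(E^+,E^-):W^2\to C$ by $(Ev)_t=v^\pm_{p_t}$ for pairs of type $\pm$, and by $(Ev)_t=0$ for inner pairs. On the part of $C$ supported on end pairs, $\cP$ is unitary and its fixed space is $EW^2$. The operator $N=E^*E$ multiplies $v_p^\pm$ by the number of $\Gamma_p$-orbits of edges at $p$. Put
\[
\mu f=N^{-1}E^*f(0),\qquad\text{so that}\qquad\mu E=1.
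\]

For $F=\cN f$, let $F(p)\in C$ be the family equal to $F_t(h_{p_t})$ on end pairs and to $0$ on inner pairs. Define
\[
\sa f=(\sa^+f,\sa^-f)=E^*F(p)\in W^2.
\]
Finally, define $i_s:W\to\cB$ and $\beta:\cB\to W$ by
\[
(i_sv)_{([p,q],J)}=e_p-e_q,\qquad
\langle\beta f,v\rangle=\sum_{t\bmod\Gamma}\Big[\langle f_t(h_r),v_r\rangle\Big]_{r=\text{initial point of }J_t}^{r=\text{terminal point of }J_t}.
\]
The maps $\sa$, $i_s$ and $\beta$ are entire in $s$. The map $i_s$ is injective for $s\neq0$, because $D_I$ is not constant on any arc.

\begin{lemma}\label{l:three}
For $\Re(s)$ large we have:
\begin{enumerate}
\item[(i)] $\sa^-(1-\cL_s)^{-1}E^-=P(s)$;
\item[(ii)] $\sa\,i_s=0$ and $(1-\cL_s)i_sv=E(-\lambda v,v)$;
\item[(iii)] $\beta E=0$ and $\beta(1-\cL_s)=\sa^+-\sa^-$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Expand the inverse in a geometric series. The $q$-component is a sum, modulo $\Gamma_q$, over chains $\cdots\supset I_n\supset I_{n+1}\supset\cdots$ of successive children. In these chains $I_n$ has a fixed initial point $p$ for $n\ll0$, it has initial point $q$ for $n\gg0$, and not all steps have type $-$. A chain contributes $\Pi_qe_p(h_q)$. It is the line in the dual tree which joins two ends determined by $p$ and $q$. So there is exactly one chain for each $p\neq q$, and for $p=q$ the only line is the excluded one.

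(ii) In the notation \eqref{e:tn}, telescoping gives $(\cN i_sv)_{t_n}=e_{q_{n-1}}-e_{q_{n-2}}$. The sum of these terms over a period, evaluated at $h_p$, is killed by $\Pi_p$. Also $e_{q_n}\to0$ as $n\to-\infty$, so $((1-\cL_s)i_sv)_{t_n}=-e_p$. On $[q_n,p]$, counterclockwise transport of $v_p$ is $\lambda$ times its transport within the arc. Pairs of type $-$ are treated in the same way and give $e_p$. Inner pairs give $0$.

(iii) The sum defining $\beta Ev$ telescopes around each cusp. In $\beta\cL_sf$, collect the terms which come from a given $f_{t'}$, where $t'=(I',I)$. They telescope over the arcs of the successors of $t'$. As the division points $r$ accumulate at an endpoint of $I$, the values $f_{t'}(h_r)$ tend to $0$. So $\beta f-\beta\cL_sf$ consists of the terms of $\beta f$ at those endpoints of $I$ which lie in $J_{t'}$. These make up $\sa^+f-\sa^-f$.
\end{proof}

\subsection{Removing the divergent part}
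For each end pair $t=(I,J)$ choose a gauge $\hat\sigma_t$ over the closed arc $J$, equivariantly, such that $\hat\sigma_t(h_{p_t})=0$ and such that $\hat\sigma_t=\delta_{p_t}$ at $q_t$. For $c\in C$, let $Qc$ be the family of sections $e^{-s\hat\sigma_t}c_t$ on end pairs, and $0$ on inner pairs. For $\Re(s)$ large and $v\in W^2$, put
\[
Yv=\sum_{n\geq0}\big(\cP^nQEN^{-1}v\big)'\in\cB'.
\]
This series depends on the shape of the cusps, and we shall not continue it.

Write $\int G\in C$ for the family $\int_0^1G_t$. The function $e^{-s(\hat\sigma_t-\delta_{p_t})}$ equals $1$ at $q_t$ and tends to $0$ at $p_t$. Unfolding the sum therefore gives
\begin{equation}\label{e:Y}
E^*\textstyle\int Yv=-v .
\end{equation}
Define $B:\cB\to C\oplus\cB'=\cB$ by
\[
Bf=\big(f(0)-\cP f(1),\ f'+Y\mu f\big).
\]
Then $B-1$ has finite rank. By a Schur complement, $\det B$ is the determinant on $C$ of $1-\cP+\cP\int Y\mu$. Since $E^*\cP=E^*$, the formulas \eqref{e:rdet}, \eqref{e:cyclic} and \eqref{e:Y} give
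\begin{equation}\label{e:B}
\det B=|\kappa|^2,\qquad\text{and}\qquad\mu f=-E^*\big(c+\textstyle\int G\big)\quad\text{if }Bf=(c,G).
\end{equation}
Now define
\[
T_s=B\big((1-E\mu)(1-\cL_s)+E\sa\big),\qquad l_s=(\beta-\mu^++\mu^-)B^{-1}.
\]
By Lemma \ref{l:three} we have $T_si_s=0$ and $l_sT_s=0$.

\begin{lemma}\label{l:T}
The family $T_s$ continues to an admissible family. At $s=0$, the $\cB'$-component of $T_0f$ is $(1-\cL_0')f'$, and
\[
T_0|_C=1-\cS,\qquad\text{where }\cS=\cP+\cN.
\]
The map $l_s:\cB\to W$ is entire, and it is surjective for every $s$.
\end{lemma}

\begin{proof}
Let $F=\cN f$. We can write $F(p)=EN^{-1}\sa f+(1-\cP)c_f$, where $c_f\in C$ depends linearly on $F(p)$. Put
\[
F^0=F-QEN^{-1}\sa f-(1-\cP)Qc_f .
\]
For each end pair, $F^0_t$ vanishes at $p_t$. We have $BEv=(0,Yv)$, so the terms which contain $Y$ cancel. What remains is
\begin{equation}\label{e:T}
T_sf=\Big(f(0)-\cP f(1)-F(0),\ \ f'-(Qc_f)'-\sum_{n\geq0}(\cP^nF^0)'\Big).
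\end{equation}

If $f(0)=f(1)=0$, then $F^0=F$, and the second component of \eqref{e:T} is that of $(1-\cL_s^\flat-\cM_s)f$. If $f$ is affine, then in the gauge $\hat\sigma_t$ the section $F_t^0$ is $C^{1+\alpha}$ on the closed arc $J$, is entire in $s$, and vanishes at $p_t$. The series in \eqref{e:T} then converges for $\Re(s)>-\epsilon$ by Lemma \ref{l:cusp}. So $T_s$ is admissible. At $s=0$ the sections $Qc$ are constant, and the assertions about $T_0$ follow from \eqref{e:T}.

By the definition of $\beta$ and by \eqref{e:B},
\begin{equation}\label{e:l}
\langle l_s(c,G),v\rangle=\sum_{t\bmod\Gamma}\pm\Big(x_t\big\langle c_t+\textstyle\int G_t,v_{p_t}\big\rangle-e^{-s\sigma_t(h_{q_t})}\langle c_t,v_{q_t}\rangle\Big).
\end{equation}
The sign is negative exactly for pairs of type $-$. We have $x_t=1$ for end pairs and $x_t=e^{-s\sigma_t(h_{p_t})}$ for inner pairs. This expression is entire, and taking $c=0$ shows that $l_s$ is onto.
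\end{proof}

\begin{theorem}\label{t:cont}
The function $\Lambda(s)=R(s)\det P(s)$ continues holomorphically to $\Re(s)>0$ and meromorphically to $\Re(s)>-\epsilon$. If $\xi:W\to\cB$ is linear and $\psi:\cB\to W$ is a linear combination of point evaluations, then
\begin{equation}\label{e:main}
\Det(T_s+\xi\psi)=|\kappa|^2\lambda^{-\tau_0}\det(\psi i_s)\det(l_s\xi)\,\Lambda(s).
\end{equation}
\end{theorem}

\begin{proof}
Let $\Re(s)$ be large, and put
\[
A=B^{-1}T_s(1-\cL_s)^{-1}=1+E\big(\sa(1-\cL_s)^{-1}-\mu\big).
\]
By Proposition \ref{p:det}(ii), \eqref{e:rdet} and \eqref{e:B}, formula \eqref{e:main} is equivalent to
\[
\rdet\big(A;(1-\cL_s)i_s,\ \beta-\mu^++\mu^-\big)=\lambda^{-\tau_0}\det P(s).
\]
We evaluate the left side by adding $E^+\mu^+$ to $A$. By Lemma \ref{l:three}, the last two factors in \eqref{e:rdet} are then $(-\lambda)^{\tau_0}$ and $(-1)^{\tau_0}$. The operator $A+E^+\mu^+$ is the identity modulo $EW^2$. On $EW^2$ it has the matrix
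\[
\begin{pmatrix}P_{++}+1&P_{+-}\\P_{-+}&P_{--}\end{pmatrix},\qquad\text{where}\quad (P_{\pm\pm})=\sa(1-\cL_s)^{-1}E .
\]
By Lemma \ref{l:three}(iii), $P_{++}=P_{-+}$ and $P_{+-}=P_{--}$. So the determinant is $\det P_{--}=\det P(s)$, which proves \eqref{e:main}.

Given $s_0\neq0$, choose $\xi$ and $\psi$ so that $\psi i_{s_0}$ and $l_{s_0}\xi$ are invertible. The continuation now follows from Propositions \ref{p:forms} and \ref{p:det}(i).
\end{proof}

\section{The order and the value at $s=0$}\label{s:zero}

\begin{theorem}\label{t:zero}
If $k\notin\Z$, then $\Lambda(s)$ is holomorphic at $s=0$ and
\begin{equation}\label{e:value}
\Lambda(0)=\frac{(1-\lambda)^{m(2g-2+\rho+\tau)}}{(1-\bar\lambda)^{\tau_0}\ \bar\kappa\ \prod_{j=1}^\rho\det(1-\chi(R_j))}.
\end{equation}
If $k\in\Z$, then
\begin{equation}\label{e:order}
\ord_{s=0}\Lambda(s)=m(2g-2+\rho+\tau)-\tau_0-\tilde\tau_0 .
\end{equation}
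\end{theorem}

\begin{remark}
For $K=-1$, formula \eqref{e:order} and the absolute value of \eqref{e:value} are the formulas of \cite[Theorem 3.6]{JLS24}, where the order of $\det P$ at zero is called $n_0$. In making the comparison, the quantity $2g-2-\rho+\tau$ in the exponent of $\sin(\pi k)$ there should be read as $2g-2+\rho+\tau$, in agreement with their formula for the order.
\end{remark}

Let $n_1$ be the number of orbits of edges, and let $n_2$ be the number of orbits of tiles with trivial stabilizer. Each elliptic point is either the center of a tile or a point of order two on an edge. The surface $M$ retracts onto the dual graph, which has $n_2+\rho$ vertices and $n_1$ edges. Hence
\begin{equation}\label{e:euler}
n_1-n_2=2g-2+\rho+\tau .
\end{equation}

Let $C_\cE$ be the space of families $(c_I)_{I\in\cE}$, where $c_I$ is a parallel section over $I$. Define $\res:C_\cE\to C$ and $\add:C\to C_\cE$ by
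\[
(\res c)_{(I,J)}=c_I|_J,\qquad(\add c)_J=\sum_Ic_{(I,J)}.
\]
Then $\cS=\res\circ\add$. Put $\cS_\cE=\add\circ\res$.

\subsection{Proof of Theorem \ref{t:zero} when $k\notin\Z$}
Here $1-\cL_0'$ is invertible. Take $\xi$ with values in $C$. By Lemma \ref{l:T},
\begin{equation}\label{e:finite}
\Det(T_0+\xi\psi)=\det\big(1-\cS+\xi\psi\big|C\big).
\end{equation}

We define two operators on $C_\cE$. Let $(\iota c)_J$ be the counterclockwise continuation of $c_{\bar J}$ to $J$. The sides of the tile $\Delta(\bar J)$ cut off arcs which partition $\partial X$, and $J$ is one of them. Let $J'$ be the arc which precedes $J$, and let $(\sr c)_J$ be the counterclockwise continuation of $c_{J'}$ to $J$.

Then $\iota^2=\lambda$. On the arcs cut off by a tile with $n$ sides we have $\sr^n=\lambda$. The parents of $J$ are the complements of the other $n-1$ arcs, so $\cS_\cE=(\sr+\dots+\sr^{n-1})\iota^{-1}$ there. It follows that $(1-\sr)\cS_\cE=\sr\iota^{-1}-\iota$, and hence
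\begin{equation}\label{e:factor}
(1-\sr)(1-\cS_\cE)=(1-\sr\iota^{-1})(1+\iota).
\end{equation}
Since $\lambda\neq1$, both $1-\sr$ and $1+\iota$ are invertible.

Define $\sfs:W\to C_\cE$ by $(\sfs v)_{[p,q]}=v_p$. From the definition of $i_s$ and from \eqref{e:l},
\[
i_0=\res\,(1-\iota)\sfs,\qquad l_0|_C=-\sfs^*(1-\sr)\add .
\]
Note that $(1+\iota)(1-\iota)\sfs=(1-\lambda)\sfs$. With \eqref{e:factor}, this shows that $\add\,i_0=(1-\iota)\sfs$ and $l_0\res=-\sfs^*(1-\sr)$. In particular $i_0$ is injective and $l_0|_C$ is surjective. So \eqref{e:main} and \eqref{e:finite} show that $\Lambda$ is holomorphic at $0$, with
\[
|\kappa|^2\lambda^{-\tau_0}\Lambda(0)=\rdet(1-\cS;i_0,l_0).
\]

Take $\xi$ to factor through $\res$ and $\psi|_C$ to factor through $\add$. The identity $\det(1-A_1A_2)=\det(1-A_2A_1)$ then allows us to replace $\cS$ by $\cS_\cE$. The operator $\sr\iota^{-1}$ is the shift from $[p,q_{n+1}]$ to $[p,q_n]$. So \eqref{e:factor} and \eqref{e:cyclic} give
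\[
\rdet(1-\cS;i_0,l_0)=\frac{\det(1+\iota)}{\det(1-\sr)}\,\rdet\big(1-\sr\iota^{-1};(1-\lambda)\sfs,-\sfs^*\big)
=\frac{\det(1+\iota)}{\det(1-\sr)}\cdot\frac{\kappa}{(\lambda-1)^{\tau_0}}.
\]

It remains to compute the two determinants. An orbit of edges contributes $(1-\lambda)^m$ to $\det(1+\iota)$ if its stabilizer is trivial. If it is reversed by $R_j$, it contributes
\[
\det(1+\chi(R_j))=(1-\lambda)^m/\det(1-\chi(R_j)).
\]
An orbit of tiles contributes $(1-\lambda)^m$ to $\det(1-\sr)$ if its stabilizer is trivial. It contributes $\det(1-\chi(R_j))$ if its stabilizer is generated by $R_j$. Together with \eqref{e:euler}, this proves \eqref{e:value}. \qed

\subsection{Proof of Theorem \ref{t:zero} when $k\in\Z$}
Now $\cV=\partial X\times V$, and $\chi$ is a representation of $\Gamma$.

\subsubsection{The kernel on constants}
Let $Z=\ker(1-\cS)$, which we identify with $\ker(1-\cS_\cE)$. A family $c$ lies in $Z$ if and only if
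\[
c_I+c_{\bar I}=\sum_{\Delta(I')=\Delta(I)}c_{I'}\qquad\text{for all }I\in\cE.
\]
The right side is then the same for adjacent tiles, so it is a fixed vector $v\in V_0$. The family $c_I-v/2$ changes sign when $I$ is replaced by $\bar I$. Its sum over a tile with $n$ sides is $(1-n/2)v$. Take the inner product with $v$ and add over the orbits of tiles, with weights $1/|\Gamma_\Delta|$. We find that $|v|^2$ times the Euler characteristic of $M$ is zero, so $v=0$.

Thus $Z$ consists of the antisymmetric families whose sum over each tile vanishes. The map which forms these sums is adjoint to the coboundary of the dual tree, so its cokernel has dimension $m_0$. An edge reversed by $R_j$ carries $m-\dim\ker(1-\chi(R_j))$ parameters, and a tile fixed by $R_j$ imposes $\dim\ker(1-\chi(R_j))$ conditions. Hence, by \eqref{e:euler},
\begin{equation}\label{e:dimZ}
\dim Z=m(2g-2+\rho+\tau)-\tilde\tau_0+m_0 .
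\end{equation}

Each $c\in Z$ has the form $c_{[p,q]}=\Phi(p)-\Phi(q)$. Here $\Phi:\cC\to V$ is equivariant for an affine isometric action of $\Gamma$ on $V$ with linear part $\chi$. If this action has a fixed point, then $c\in i_0W$.

\subsubsection{Absence of Jordan chains}

\begin{lemma}\label{l:energy}
Let $c\in Z$ and $f_1\in\cB$, and suppose that $T_s(c+sf_1)=O(s^2)$. Then $c\in i_0W$.
\end{lemma}

\begin{proof}
\emph{Step 1: extension to the open arcs.} Put $f=c+sf_1$, and write $\equiv$ for equality modulo $s^2$. By \eqref{e:B} and the definition of $T_s$, we have $\sa f=-E^*(c'+\int G)$ if $T_sf=(c',G)$. So $\sa f\equiv0$.

For an end pair $t=(I,J)$, the form $(Qc_f)'+\sum_n(\cP^nF^0)'$ in \eqref{e:T} is defined on all of $J\setminus\{p_t\}$. Let $\hat f_t$ be its primitive, in the gauge $\delta_{p_t}$, which agrees with $f_t$ at $q_t$. For inner pairs let $\hat f_t=f_t$. By \eqref{e:T}, we have $\hat f_t\equiv f_t$ on $J_t$ and $(1-\cP)\hat f\equiv\cN f$. Therefore $\hat f_{(I,J)}\equiv\sum_{I'}\hat f_{(I',I)}$ on $J$.

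Write the last sum as $c_I-su_I$ modulo $s^2$. Then $u_I$ is a $C^1$ function of horofunctions centered in the interior of $I$. It satisfies $u_I(h+x)=u_I(h)+xc_I$, and $u_J$ is the sum of the $u_I$ over the parents $I$ of $J$. For $I=[p,q]$ put
\[
U_I=u_I-\Phi(p)\delta_p+\Phi(q)\delta_q,\qquad M_I=-dU_I/dD_I .
\]
These are functions on the interior of $I$. The family $M_I$ is equivariant for the affine action.

We claim that each $M_I$ is bounded. On end pairs $F^0=sF^1+O(s^2)$, where $F^1_t$ is $C^1$ on the closed arc $J$. For an end pair $t=(I,J)$, the definition of $\hat f_t$ gives
\[
d(u_I-c_I\delta_{p_t})=(c_f)_t\big|_{s=0}\;d(\hat\sigma_t-\delta_{p_t})-\sum_{n\geq0}(\cP^ndF^1)_t\qquad\text{on }J\setminus\{p_t\}.
\]
The form $(\cN\omega)_t$ is continuous and positive on the closed arc $J$. So it dominates, up to a constant, both $dF_t^1$ and the continuous form $d(\hat\sigma_t-\delta_{p_t})\mp dD_I$, where $\pm$ is the type of $t$. By \eqref{e:D} we have $\sum_n(\cP^n\cN\omega)_t\leq dD_I$. Hence the displayed form is $O(dD_I)$. It differs from $dU_I$ by a constant vector times $dD_I$, and the claim follows.

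\emph{Step 2: a non-negative form for each tile.} Extend $U_I$ to the interior of $\bar I$ by $U_I=-U_{\bar I}$. Since $D_I=-D_{\bar I}$, the function $M_I=M_{\bar I}$ is then continuous off the endpoints of $I$. For a tile $\Delta$, the sums of $U_I$ and of $D_I$ over the arcs with $\Delta(I)=\Delta$ vanish. Let $x_\Delta$ be the average of $\Phi$ over the vertices of $\Delta$, and put
\[
\Omega_\Delta=\sum_{\Delta(I)=\Delta}|M_I-x_\Delta|^2\,dD_I .
\]
On an arc $J$ cut off by a side of $\Delta$, the function $M_J$ is the average of the $M_I$ over the parents of $J$, with weights $dD_I$. Therefore
\begin{equation}\label{e:variance}
\Omega_\Delta=\sum_{I\text{ parent of }J}|M_I-M_J|^2\,dD_I\geq0\qquad\text{on }J.
\end{equation}

\emph{Step 3: its integral vanishes.} Let $L$ be large. For an edge with endpoints $p,q$, remove from $\partial X$ the arc around $p$ on which $\delta_q-\delta_p>L+\delta(p,q)$, and the corresponding arc around $q$. Write $\int^L$ for the integral over what remains. The function $D_I$ has the same value at the two ends of each removed arc, so $\int^LdD_I=0$.

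For two edges $\{p,q\}$ and $\{p,q'\}$, the function $\delta_q-\delta(p,q)-\delta_{q'}+\delta(p,q')$ tends to $0$ at $p$. So the two arcs removed around $p$ differ by a set whose measure for $|dD_I|$ tends to $0$ as $L\to\infty$. Since the $M_I$ are bounded, we obtain
\[
\mathcal Q:=\sum_{\Delta\bmod\Gamma}\frac1{|\Gamma_\Delta|}\int_{\partial X}\Omega_\Delta
=\lim_{L\to\infty}\sum_{I\bmod\Gamma}\int^L|M_I-x_{\Delta(I)}|^2\,dD_I .
\]
Combine the terms for $I$ and $\bar I$. The terms with $|M_I|^2$ cancel, and the constant terms integrate to zero. Let $j_I$ be the increment of $U_I$ across the arc removed around the initial point of $I$. Then $\int^LdU_I=j_{\bar I}-j_I$, and so
\begin{equation}\label{e:Q}
\mathcal Q=-2\lim_{L\to\infty}\sum_{I\bmod\Gamma}\Re\big\langle j_I,\ x_{\Delta(I)}-x_{\Delta(\bar I)}\big\rangle .
\end{equation}

Fix $p\in\cC$, with neighbours $q_n$. Put $I_n=[p,q_n]$, $j_n=j_{I_n}$ and $y_n=x_{\Delta(I_n)}-\Phi(p)$. We have $\Delta(\bar I_n)=\Delta(I_{n+1})$. Under $\Gamma_p$, both $j_n$ and $y_n$ transform by the unitary representation $\chi$. Summation by parts over a period shows that $p$ contributes
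\[
\sum_n\Re\langle j_n,y_n-y_{n+1}\rangle=\sum_n\Re\langle j_n-j_{n-1},y_n\rangle
\]
to the sum in \eqref{e:Q}. But $U_{I_n}-U_{I_{n-1}}$ is continuous at $p$, because up to sign it is the sum of the functions $U_I$ for the sides of $\Delta(I_n)$ which do not end at $p$. Hence $j_n-j_{n-1}\to0$, and $\mathcal Q=0$.

By \eqref{e:variance}, all the $M_I$ coincide. They define one continuous function on $\partial X$ which is equivariant for the affine action. So this action has a bounded orbit, hence a fixed point, and $c\in i_0W$.
\end{proof}

\subsubsection{Completion of the proof}
The kernel of $i_0$ is $V_0\subset W$. Let $\tilde\imath_s$ be equal to $s^{-1}i_s$ on $V_0$ and to $i_s$ on $V_0^\perp$. This family is entire, and $T_s\tilde\imath_s=0$. For $v\in V_0$ we have $(\tilde\imath_0v)'=-\omega v$, so $\tilde\imath_0$ is injective. By Proposition \ref{p:forms} and Lemma \ref{l:T},
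\[
\ker T_0=Z\oplus\tilde\imath_0V_0 .
\]
Choose $\xi$ and $\psi$ so that $\psi\tilde\imath_0$ and $l_0\xi$ are invertible. Since $l_0T_0=0$, the kernel of $T_0+\xi\psi$ is $\ker T_0\cap\ker\psi$. It has dimension $\dim Z+m_0-\tau_0$.

Suppose that $f=f_0+sf_1$ satisfies $(T_s+\xi\psi)f=O(s^2)$. Applying $l_s$ gives $\psi f=O(s^2)$, and hence $T_sf=O(s^2)$. Write $f_0=c+\tilde\imath_0v$ with $c\in Z$ and $v\in V_0$. Lemma \ref{l:energy}, applied to $f-\tilde\imath_sv$, shows that $f_0\in\tilde\imath_0W$. Since $\psi f_0=0$, we get $f_0=0$.

By Proposition \ref{p:det}(iii), the left side of \eqref{e:main} has order $\dim Z-\tau_0$ at $s=0$. The factor $\det(\psi i_s)$ has order $m_0$. So $\Lambda$ has order $\dim Z-\tau_0-m_0$, and \eqref{e:order} follows from \eqref{e:dimZ}. \qed

\section{R-torsion of the unit tangent bundle}\label{s:torsion}

Let $\cT$ denote R-torsion, normalized so that a circle with holonomy $u$ has torsion $|\det(1-u)|^{-1}$. With this normalization, Fried's conjecture for a closed surface reads $|R(0;\chi)|=\cT(SM;\chi)$. In our setting $SM$ is the interior of a compact Seifert fibered space, whose torsion we also denote by $\cT(SM;\chi)$. Let $c_j\subset SM$ be the circle of unit normals to a closed horocycle around the $j$-th cusp.

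\begin{corollary}\label{c:fried}
Let $k\notin\Z$. Then $\chi$ is acyclic on $SM$, and
\[
|\Lambda(0;\chi)|=\cT(SM;\chi)\cdot|\kappa|^{-1}\,|2\sin(\pi k)|^{-\tau_0}.
\]
In particular, if $\tau_0=0$, then $R(s;\chi)$ continues analytically to $s=0$ and
\[
|R(0;\chi)|=\cT(SM;\chi)\prod_{j=1}^\tau\cT(c_j;\chi).
\]
\end{corollary}

\begin{proof}
The Seifert fibered space collapses onto its part over the dual graph. The fibers over the $n_1$ edges and the $n_2$ ordinary vertices are circles with holonomy $\lambda^{\pm1}$. The fibers over the other vertices have holonomy $\chi(R_j)^{\pm1}$. All these circles are acyclic. The Mayer--Vietoris sequence and the multiplicativity of torsion show that $\chi$ is acyclic and that
\[
\cT(SM;\chi)=|1-\lambda|^{m(n_1-n_2)}\prod_{j=1}^\rho|\det(1-\chi(R_j))|^{-1}.
\]
Now compare with \eqref{e:value}, using \eqref{e:euler}.
\end{proof}

\begin{example}
Let $M$ be the modular orbisurface with any metric of the kind considered here. Let $\chi$ be the multiplier system of $\eta^{4k}$, where $\eta$ is the Dedekind eta function and $k\notin\Z$. Then $\chi(R_1)=e^{-\pi ik}$, $\chi(R_2)=e^{-2\pi ik/3}$ and $\chi(S_1)=e^{\pi ik/3}$, so $\tau_0=0$. Formula \eqref{e:value} becomes
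\[
R(0;\chi)=1-\frac1{4\sin^2(\pi k/6)}.
\]
Both signs occur as the weight varies.
\end{example}

\end{document}
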